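\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\title[Bounds for twisted symmetric square $L$-functions]
{Bounds for twisted symmetric square $L$-functions
via amplification by squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\Psi$ be a fixed Hecke--Maass cusp form of level one.
  We give a short proof that
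  \[
    \sum_{\varphi} L(\varphi \otimes \varphi \otimes \Psi, \tfrac12)
    \ll_\eps p^{1+\eps},
  \]
  the sum being over Hecke--Maass newforms of prime level $p$ and
  bounded eigenvalue. This contains a theorem of Nelson, who obtained
  the exponent $5/4$ unconditionally and the exponent $1$ under the
  Lindel\"of and Ramanujan conjectures. The proof uses neither
  subconvexity nor Waldspurger's formula. They are replaced by a
  positivity argument which compares a discriminant with its square
  multiples. The transformation laws that we need all come from one
  application of Poisson summation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
A cusp form $\varphi$ on $\Gamma_0(p)$ defines a probability measure on
the modular surface by
\[
  \mu_\varphi(\Psi) :=
  \langle \Psi\varphi,\varphi\rangle / \langle \varphi,\varphi\rangle .
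\]
Nelson \cite{Ne20} proved that for newforms of bounded eigenvalue and
large prime level, these measures are close to uniform in mean square,
with a power saving. The deepest input to his argument is the Weyl-type
subconvex bound of Conrey--Iwaniec \cite{CI}. We show that this input
can be removed, and that removing it leads to the conjectured exponent.

\subsection{Context}
Fix a Hecke--Maass cusp form $\Psi$ on $\SL_2(\Z)$ and a number
$\Lambda>1/4$. For a prime $p$, let $\mathcal F(p)$ be the set of
normalized Hecke--Maass newforms on $\Gamma_0(p)$ with Laplace
eigenvalue $\leq\Lambda$, and put
\[
  V_{\mathcal F(p)}(\Psi) :=
  \sum_{\varphi\in\mathcal F(p)} |\mu_\varphi(\Psi)|^2 .
\]
This sum is trivially $O(p)$. The main result of \cite{Ne20} is
\begin{equation}\label{eq:nelson}
  V_{\mathcal F(p)}(\Psi) \ll_\eps p^{1/4+\eps}.
\end{equation}
It is also shown there that the exponent $1/4$ may be dropped if $\Psi$
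satisfies the Ramanujan conjecture and its quadratic twists satisfy the
Lindel\"of hypothesis. We know of no other proof of \eqref{eq:nelson}
in the literature, and of no improvement.

For holomorphic newforms, with $\Psi$ replaced by an Eisenstein series,
the sharp bound amounts to the second moment estimate of
Iwaniec--Michel \cite{IM}. In the eigenvalue aspect, sharp variance
bounds were proved by Luo--Sarnak \cite{LS} for spectral parameters up
to $T$, by Jung \cite{Ju} for windows of length $T^{1/3+\eps}$, and
recently by Wang--Wang--Zhu \cite{WWZ} for windows of length $T^{1/5}$.
The family $\mathcal F(p)$ is the analogue of a window of bounded
length.

\subsection{Main result}
\begin{theorem}\label{thm:main}
  For all primes $p$ and all $\eps>0$,
  \[
    V_{\mathcal F(p)}(\Psi) \ll_{\Psi,\Lambda,\eps} p^{\eps}.
  \]
  In particular, \eqref{eq:nelson} holds.
\end{theorem}

Consequently $|\mu_\varphi(\Psi)|\leq p^{-\alpha}$ for all but
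$O(p^{2\alpha+\eps})$ of the forms $\varphi\in\mathcal F(p)$.

\subsection{Application to moments of triple product $L$-functions}
For even $\Psi$ and $\varphi\in\mathcal F(p)$, the triple product
formula (\cite{Ic}, \cite[\S4]{Ne11}; see \cite[\S1.3]{Ne20}) reads
\[
  |\mu_\varphi(\Psi)|^2
  = p^{-1+o(1)} L(\varphi\otimes\varphi\otimes\Psi,\tfrac12).
\]
Theorem \ref{thm:main}, whose proof does not use this formula, may
therefore be restated as follows.

\begin{theorem}
  For even $\Psi$,
  \[
    \sum_{\varphi\in\mathcal F(p)}
    L(\varphi\otimes\varphi\otimes\Psi,\tfrac12)
    \ll_{\Psi,\Lambda,\eps} p^{1+\eps}.
  \]
\end{theorem}

\subsection{Method}
We first describe the idea informally. Let $b(D)$ be the normalized
Fourier coefficients of the half-integral weight lift of $\Psi$. Using
the theta correspondence and Bessel's inequality, Nelson reduces the
problem to estimating the first of the two sums
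\[
  \frac1p\sum_{0<|n|<p}\Bigl(\frac{p}{|n|}\Bigr)^{1/2}|b(pn)|^2,
  \qquad
  \frac1p\sum_{0<|n|<p}|b(pn)|^2 .
\]
He proves that the second is $O(1)$. This controls the large values of
$|n|$ in the first, and he treats the small values by subconvexity.

Our observation is that the two sums have the same size, up to a factor
$p^\eps$. A fundamental discriminant $pn$ occurs in the second sum
together with about $(p/|n|)^{1/2}$ multiples $pnk^2$. By Shimura's
relation \cite{Sh} and the Rankin--Selberg estimate, $b(pnk^2)$ has the
same size as $b(pn)$ in mean square over $k$. So the weight
$(p/|n|)^{1/2}$ is already present in the unweighted sum.

We also shorten the reduction to these sums. The theta kernel is
symmetric in two of its variables, and this symmetry gives both its
modularity and the period identity. Introducing a characteristic into
the kernel lets us work at the two cusps of $\Gamma_0(p)$, without
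level $4$, theta multipliers or half-integral weight Whittaker
functions. The bound for the second sum then follows from the fact that
twisting by a quadratic character does not increase the $L^2$-norm of a
Fourier series.

The overall strategy, the function $h^\sharp$ below and the bound for
its $L^2$-norm are due to Nelson \cite{Ne20}; we reprove what we need.
The identity in Lemma \ref{lem:shimizu} is an explicit case of
Shimizu's theorem \cite{Sz} (see also \cite{KNS}), and proving such
identities by partial Poisson summation is a standard technique
(cf.\ \cite{Ni}). Section \ref{sec:diagonal} adapts the theta
decomposition of Jacobi forms \cite[\S5]{EZ}. Enlarging a sum over
discriminants by positivity is familiar from Heath-Brown's quadratic
large sieve \cite{HB}. The closest precedent that we know for our use
of it is X.~Li's enlargement by squares of primes \cite{Li}.

\section{Division of the proof}

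Here we deduce Theorem \ref{thm:main} from four assertions,
\eqref{eq:theta-norm}--\eqref{eq:basic}, which are proved in the
remaining sections.

\subsection{Notation}
We may suppose that $p$ is odd. Implied constants depend at most on
$\Psi$, $\Lambda$ and $\eps$. Put $\Gamma:=\SL_2(\Z)$,
$X_N:=\Gamma_0(N)\backslash\HH$ and $e(x):=e^{2\pi i x}$. We write
$z=x+iy$ and $w=u+iv$ for points of $\HH$, and set
\[
  \sigma_w:=\begin{pmatrix} v^{1/2}&uv^{-1/2}\\0&v^{-1/2}\end{pmatrix},
  \qquad y_0:=\frac{\sqrt3}{2},
  \qquad \Omega_q:=\{z: 0\leq x\leq q,\ y\geq y_0\}.
\]
Inner products and norms of functions are taken on $X_p$ with respect
to $d\mu(z)=y^{-2}dx\,dy$, of total mass $(p+1)\pi/3$. A newform of
eigenvalue $1/4-\nu^2$ is normalized by
\begin{equation}\label{eq:phi}
  \varphi(z)=2y^{1/2}\sum_{n\neq0}\lambda_\varphi(n)
  K_\nu(2\pi|n|y)e(nx),\qquad \lambda_\varphi(1)=1 .
\end{equation}
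The $\lambda_\varphi(n)$ are real, and
$\overline{\varphi(z)}=\varphi(-\bar z)=\lambda_\varphi(-1)\varphi(z)$.
The Hecke eigenvalues of $\Psi$ are denoted $\lambda(n)$.

\subsection{Standard inputs}
Beyond the basic theory of Maass newforms, we use three classical
results.
\begin{enumerate}
\item[(A)] (Hoffstein--Lockhart \cite{HL}.) For
  $\varphi\in\mathcal F(p)$, we have $\|\varphi\|^2\gg p^{1-\eps}$.
\item[(B)] (Rankin--Selberg; see \cite[\S8.2]{Iw}.) For $K\geq1$, we
  have $\sum_{k\leq K}\lambda(k)^2\asymp K$.
\item[(C)] (Equidistribution of closed horocycles \cite{Sa}.) For
  fixed $p$ and $f\in C_c(X_p)$, the integral $\int_0^1f(x+iy)\,dx$
  tends to $\mu(X_p)^{-1}\int_{X_p}f\,d\mu$ as $y\to0$.
\end{enumerate}
No rate or uniformity in $p$ is required in (C).

\subsection{The lift and its Fourier expansion}
Let $\cQ$ be the set of integral binary quadratic forms
$Q=[A,B,C]=AX^2+BXY+CY^2$, regarded as functions of column vectors, and
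let $\cQ_D$ consist of those with discriminant $D(Q):=B^2-4AC$ equal to
$D$. For any real form, put $|Q|^2:=A^2+B^2/2+C^2$ and
$|Q|_w:=|Q\circ\sigma_w|$. For $D\neq0$ and $\rho>0$, define
\begin{equation}\label{eq:b}
  b(D,\rho):=\frac{\rho^{3/4}}{|D|^{1/4}}\int_{X_1}\Psi(w)
  \sum_{Q\in\cQ_D}\exp\Bigl(-\pi\rho\frac{|Q|_w^2}{|D|}\Bigr)\,d\mu(w).
\end{equation}
This vanishes unless $D$ is a discriminant, that is, an integer
$\equiv0,1\pmod 4$. Define $h=(h_0,h_1):\HH\to\mathbb C^2$ and
$h^\sharp=(h_0^\sharp,h_1^\sharp)$ by
\begin{align}
  h_r(z)&:=\sum_{0\neq D\equiv r\,(4)}
  \frac{b(D,|D|y)}{|D|^{1/2}}\,e\Bigl(-\frac{Dx}{4}\Bigr),
  \label{eq:h}\\
  h_r^\sharp(z)&:=p^{1/2}\sum_{\substack{0\neq D\equiv r\,(4)\\ p\mid D}}
  \frac{b(D,|D|y/p^2)}{|D|^{1/2}}\,e\Bigl(-\frac{Dx}{4p^2}\Bigr).
  \label{eq:hsharp}
\end{align}
Thus $h$ is a vector-valued version of the lift studied in \cite{KS}.
With $|\cdot|$ the Euclidean norm on $\mathbb C^2$, set
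\[
  J(\kappa):=\int_{\Omega_p}y^\kappa\,|h^\sharp(z)|^2\,d\mu(z).
\]

\subsection{Completion of the proof}
In \S\ref{sec:prelim} we construct a function $\Theta$ on $X_p$ with
\begin{equation}\label{eq:theta-norm}
  \|\Theta\|^2\ll p+J(\tfrac12).
\end{equation}
In \S\ref{sec:norm}, \S\ref{sec:identity} and \S\ref{sec:basic},
respectively, we prove that
\begin{align}
  J(0)&\ll p, \label{eq:J0}\\
  \langle\Theta,\varphi\rangle&=2\mu_\varphi(\Psi)\|\varphi\|^2
  \qquad(\varphi\in\mathcal F(p)), \label{eq:period}\\
  J(\tfrac12)&\ll 1+p^\eps J(0). \label{eq:basic}
\end{align}
Distinct newforms are orthogonal, so Bessel's inequality gives
\[
  4\sum_{\varphi\in\mathcal F(p)}|\mu_\varphi(\Psi)|^2\|\varphi\|^2
  \leq\|\Theta\|^2\ll p^{1+\eps}.
\]
Theorem \ref{thm:main} now follows from (A).

\section{Preliminaries}\label{sec:prelim}

For fixed $p$, the theta series below grow at most polynomially toward
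the cusps of a fixed fundamental domain, even with their terms replaced
by absolute values. Since cusp forms decay exponentially, all the
unfoldings and interchanges that we make are justified by absolute
convergence.

\subsection{Strips}
If $f\geq0$ is $\Gamma_0(p)$-invariant, then
\begin{equation}\label{eq:strips}
  \int_{X_p}f\,d\mu\asymp
  \int_{\Omega_1}f(z)\,d\mu(z)+\int_{\Omega_p}f(-1/z)\,d\mu(z).
\end{equation}
Indeed, the right side is the integral over $\Omega_1$ of the
$\Gamma$-invariant trace $f(z)+\sum_{j=0}^{p-1}f(-1/(z+j))$. The
translate $\Omega_1-\frac12$ contains the standard fundamental domain
for $\Gamma$, and is covered by that domain and its image under
$z\mapsto-1/z$.

\subsection{Binary quadratic forms}

\subsubsection{}
Let $\ell$ be a prime and $Q\in\cQ_D$. With $\chi_D$ the Kronecker
symbol, the number of zeros of $Q$ in $\mathbb P^1(\mathbb F_\ell)$ is
\begin{equation}\label{eq:zeros}
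  1+\chi_D(\ell)+\ell\,1_{\ell\mid Q}.
\end{equation}
The number of double zeros is $1_{\ell\mid D}+\ell\,1_{\ell\mid Q}$,
where every point counts as a double zero if $\ell\mid Q$.

\subsubsection{}
The norm $|Q|$ is rotation invariant, so
$|Q\circ g|_w=\det(g)\,|Q|_{gw}$ whenever $\det g>0$. Also
$|Q|_w^2\geq|D(Q)|/2$. For $w$ in the standard fundamental domain we
have $|Q|\ll v|Q|_w$, and therefore
\[
  \sum_{Q\in\cQ_D}e^{-\pi y|Q|_w^2}
  \leq e^{-\pi|D|y/4}\sum_{Q\in\cQ}e^{-\pi y|Q|_w^2/2}
  \ll e^{-\pi|D|y/4}(1+vy^{-1/2})^3 .
\]
Integration against $|\Psi|$ gives the trivial bound
\begin{equation}\label{eq:trivial}
  |D|^{-1/2}\,b(D,|D|y)\ll(y^{3/4}+y^{-3/4})\,e^{-\pi|D|y/4}.
\end{equation}

\subsubsection{}
The forms of discriminant zero will contribute nothing:
\begin{equation}\label{eq:disc0}
  \int_{X_1}\Psi(w)\sum_{Q\in\cQ_0}e^{-\pi y|Q|_w^2}\,d\mu(w)=0 .
\end{equation}
For $Q=0$, use $\int_{X_1}\Psi\,d\mu=0$. Every other $\Gamma$-orbit in
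$\cQ_0$ contains a form $[0,0,n]$, whose stabilizer is that of the cusp
$\infty$. As $|[0,0,n]|_w=|n|/v$ is independent of $u$, the orbit
unfolds to an integral of the constant term of $\Psi$, which is zero.

\subsection{The theta kernel}

\subsubsection{}
For $\alpha\in M_2(\R)$, let $\|\alpha\|^2$ be the sum of the squares
of its entries, and put
\[
  \phi(\alpha;w,w',z):=y\,e(x\det\alpha)
  \exp\bigl(-\pi y\|\sigma_w^{-1}\alpha\sigma_{w'}\|^2\bigr).
\]
For $g,g'\in\SL_2(\R)$, we have
\begin{equation}\label{eq:equiv}
  \phi(g\alpha g'^{-1};gw,g'w',z)=\phi(\alpha;w,w',z).
\end{equation}
A Fourier transform in the top row interchanges $w$ and $z$:
\begin{equation}\label{eq:fourier}
  \int_{\R^2}\phi\bigl(\sm{a}{b}{c}{d};w,w',z\bigr)\,e(a'b-ab')\,da\,db
  =\phi\bigl(\sm{a'}{b'}{c}{d};z,w',w\bigr).
\end{equation}
To check this, we may multiply on the right by $\sigma_{w'}$ and so
assume that $w'=i$. Write $\xi=(a,b)$, $\xi'=(a',b')$, $\eta=(c,d)$ and
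$\xi\wedge\eta=ad-bc$. The integrand is
\[
  y\,e\bigl(\xi\wedge(x\eta-\xi')\bigr)
  \exp\bigl(-\pi\tfrac yv|\xi-u\eta|^2-\pi yv|\eta|^2\bigr).
\]
Its integral over $\xi$ is
$v\,e(u\,\xi'\wedge\eta)
\exp(-\pi\tfrac vy|\xi'-x\eta|^2-\pi yv|\eta|^2)$, which is the right
side of \eqref{eq:fourier}.

\subsubsection{}
Let $(M,N)$ be one of $(1,1)$, $(1,p)$, $(p,1)$, and let
$R_{M,N}:=\sm{\Z}{M^{-1}\Z}{N\Z}{\Z}$. This lattice is stable under
conjugation by $\Gamma_0(MN)$. For a column vector
$\tau=\binom ts\in\R^2$, define
\begin{equation}\label{eq:kernel}
  \vartheta_{M,N}^\tau(w,w',z):=\frac1M\sum_{\alpha\in R_{M,N}}
  e\bigl(-t(s+\tr\alpha)\bigr)\,\phi(\alpha+sI;w,w',z).
\end{equation}
Increasing $t$ or $s$ by $1$ multiplies this by $e(-s)$ or $e(t)$,
respectively.

Apply Poisson summation to $(a,b)\in\Z\times M^{-1}\Z$. The dual
variables are $(a',b')\in M\Z\times\Z$, the factor $1/M$ cancels, and
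by \eqref{eq:fourier} the new summand is
$e(sb'-td)\,\phi\bigl(\sm{a'}{b'+t}{c}{d+s};z,w',w\bigr)$. In terms of
the columns $\mathbf m=\binom{a'}{c}$ and $\mathbf n=\binom{b'}{d}$,
\begin{equation}\label{eq:poisson}
  \vartheta_{M,N}^\tau(w,w',z)=
  \sum_{\mathbf m\in M\Z\times N\Z}\ \sum_{\mathbf n\in\Z^2}
  e\bigl(\det(\mathbf n,\tau)\bigr)\,
  \phi\bigl((\mathbf m,\mathbf n+\tau);z,w',w\bigr).
\end{equation}
Each $\gamma\in\Gamma_0(N)$ preserves $\Z\times N\Z$, and
$S:=\sm{0}{-1}{1}{0}$ carries $p\Z\times\Z$ to $\Z\times p\Z$. Hence
\eqref{eq:equiv} and \eqref{eq:poisson} give
\begin{equation}\label{eq:modular}
  \vartheta_{1,N}^{\gamma\tau}(w,w',\gamma z)
  =\vartheta_{1,N}^\tau(w,w',z),\qquad
  \vartheta_{1,p}^{S\tau}(w,w',-1/z)=\vartheta_{p,1}^\tau(w,w',z).
\end{equation}

\subsection{Restriction to the diagonal}\label{sec:diagonal}
Set
\[
  \Theta_{M,N}^\tau(z):=\int_{X_{MN}}\Psi(w)\,
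  \vartheta_{M,N}^\tau(w,w,z)\,d\mu(w),
  \qquad \Theta:=\Theta_{1,p}^0 .
\]
By \eqref{eq:modular}, $\Theta$ is $\Gamma_0(p)$-invariant. Let
$h^\chi$ be obtained from $h$ by inserting the factor $\chi_D(p)$ in
\eqref{eq:h}, and put
\[
  H(z):=h(z)+h^\chi(z)+p^{-1/2}h(p^2z).
\]

\begin{lemma}\label{lem:diagonal}
  The function $|h|$ is $\Gamma$-invariant, $|H|$ is
  $\Gamma_0(p)$-invariant, and
  \[
    |H(-1/z)|=|h(z)+h^\sharp(z)|.
  \]
  For $y\geq y_0$, we have $\Theta(z)\ll y^{1/4}|H(z)|$ and
  $\Theta(-1/z)\ll y^{1/4}|h(z)+h^\sharp(z)|$.
\end{lemma}

\begin{proof}
  To $\alpha=\sm{a}{b}{c}{d}$, attach its trace $m$ and the form
  $Q(\mathbf v)=\det(\mathbf v,\alpha\mathbf v)$, that is,
  $Q=[c,d-a,-b]$. Then $4\det\alpha=m^2-D(Q)$ and
  $\|\sigma_w^{-1}\alpha\sigma_w\|^2=m^2/2+|Q|_w^2$. The lattice
  $R_{M,N}$ corresponds to the pairs $(m,[A,B,C])$ with
  $(A,B,C)\in N\Z\times\Z\times M^{-1}\Z$ and $m\equiv B\pmod2$.
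  Sorting by the parity $r$ of $m$, we obtain
  \begin{equation}\label{eq:factor}
    \Theta_{M,N}^\tau=\theta_0^\tau H_{M,N,0}+\theta_1^\tau H_{M,N,1},
  \end{equation}
  where, with $Q$ running over the forms just described,
  \begin{align*}
    \theta_r^\tau(z)&:=y^{1/4}\sum_{m\equiv r\,(2)}
    e\bigl(-t(s+m)\bigr)\,e\bigl((s+m/2)^2z\bigr),\\
    H_{M,N,r}(z)&:=\frac{y^{3/4}}{M}\int_{X_{MN}}\Psi(w)
    \sum_{Q:\,B\equiv r\,(2)}e\bigl(-D(Q)x/4\bigr)\,
    e^{-\pi y|Q|_w^2}\,d\mu(w).
  \end{align*}
  We claim that the vectors $H_{M,N}:=(H_{M,N,0},H_{M,N,1})$ are
  \begin{equation}\label{eq:three}
    H_{1,1}=h,\qquad H_{1,p}=H,\qquad H_{p,1}=h^\sharp+h .
  \end{equation}
  The first equality follows from \eqref{eq:b} and \eqref{eq:disc0}.

  For $H_{1,p}$, the sum is over those $Q\in\cQ$ for which $\binom10$
  is a zero modulo $p$. Write the integral over $X_p$ as an integral
  over $X_1$ of a sum over $\gamma\in\Gamma_0(p)\backslash\Gamma$. The
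  points $\gamma^{-1}\binom10$ run once through
  $\mathbb P^1(\mathbb F_p)$, so we get the formula for $H_{1,1}$ with
  each $Q$ weighted by its number of zeros modulo $p$. The three terms
  of \eqref{eq:zeros} contribute $h$, $h^\chi$ and
  $p\cdot p^{-3/2}h(p^2z)$.

  For $H_{p,1}$, the sum is over the forms $Q/p$, where $Q\in\cQ$ has a
  double zero at $\binom10$ modulo $p$. In the same way, we get
  $p^{-1}\cdot p^{3/2}$ times the formula for $H_{1,1}(z/p^2)$ with
  each $Q$ weighted by $1_{p\mid D(Q)}+p\,1_{p\mid Q}$. These two terms
  contribute $h^\sharp$ and $h$. This proves \eqref{eq:three}.

  As functions of $\tau\in[0,1]^2$, the series $\theta_0^\tau(z)$ and
  $\theta_1^\tau(z)$ are orthogonal, and each has squared norm
  $y^{1/2}\int_\R e^{-4\pi ys^2}ds=1/2$, as one sees by integrating
  first in $t$. So \eqref{eq:factor} gives
  \[
    |H_{M,N}(z)|^2=2\int_{\R^2/\Z^2}|\Theta_{M,N}^\tau(z)|^2\,d\tau .
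  \]
  Since $\Gamma$ preserves the measure on $\R^2/\Z^2$, the three
  transformation laws follow from \eqref{eq:modular}. The two upper
  bounds follow from \eqref{eq:modular} and \eqref{eq:factor} at
  $\tau=0$, because $\theta_r^0(z)\ll y^{1/4}$ for $y\geq y_0$.
\end{proof}

Summing \eqref{eq:trivial} over $D$ shows that
\begin{equation}\label{eq:bounded}
  |h(z)|+|H(z)|\ll1\qquad(y\geq y_0).
\end{equation}
Thus, by \eqref{eq:strips} and Lemma \ref{lem:diagonal},
\[
  \|\Theta\|^2\ll\int_{\Omega_1}y^{1/2}\,d\mu
  +\int_{\Omega_p}y^{1/2}\bigl(1+|h^\sharp|^2\bigr)\,d\mu
  \ll p+J(\tfrac12),
\]
which is \eqref{eq:theta-norm}.

\section{The $L^2$-norm of $h^\sharp$}\label{sec:norm}

We turn to \eqref{eq:J0}. By \eqref{eq:bounded} and
$\Gamma$-invariance, $|h|$ is bounded on all of $\HH$. The frequencies
in each component of $h$ differ by integers, so Parseval's identity
gives
\[
  \int_0^1|h^\chi(x+iy)|^2\,dx\leq\int_0^1|h(x+iy)|^2\,dx\ll1 .
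\]
Hence $\int_0^1|H(x+iy)|^2\,dx\ll1$, uniformly in $p$ and $y>0$. Apply
(C) to functions $f\in C_c(X_p)$ with $0\leq f\leq|H|^2$, and take the
supremum over $f$. This yields $\int_{X_p}|H|^2\,d\mu\ll p$. By Lemma
\ref{lem:diagonal} and \eqref{eq:strips},
\[
  J(0)\ll\int_{\Omega_p}\bigl(|H(-1/z)|^2+|h(z)|^2\bigr)\,d\mu(z)\ll p .
\]

\section{A triple product identity}\label{sec:identity}

Write $\vartheta:=\vartheta_{1,p}^0$. The identity \eqref{eq:period}
will follow from the next lemma and the symmetry
\begin{equation}\label{eq:symmetry}
  \vartheta(w,w',z)=\vartheta(z,w',w),
\end{equation}
which is the case $\tau=0$, $(M,N)=(1,p)$ of \eqref{eq:poisson}.

\begin{lemma}\label{lem:shimizu}
  For $\varphi\in\mathcal F(p)$,
  \[
    \int_{X_p}\vartheta(w,w',z)\,\varphi(w)\,d\mu(w)
    =2\varphi(z)\varphi(w').
  \]
\end{lemma}

\begin{proof}
  The matrices in $R_{1,p}$ whose first column is divisible by $p$ form
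  a set stable under left multiplication by $\Gamma$. They contribute
  nothing, since the trace of a newform to level one vanishes.

  The other matrices fall into left $\Gamma_0(p)$-orbits represented by
  \[
    \alpha=\begin{pmatrix}a&b\\0&d\end{pmatrix},\qquad
    a\geq1,\quad p\nmid a,\quad d\in\Z,\quad b\in\Z/d\Z .
  \]
  If $d=0$, the stabilizer is $\sm{1}{\Z}{0}{1}$ and
  $\phi(\alpha;w,w',z)$ is independent of $u$. The orbit then unfolds
  to an integral of the constant term of $\varphi$, which is zero. If
  $d\neq0$, the stabilizer is trivial. Since $-I$ acts trivially on
  $\HH$, the orbit contributes
  $2\int_\HH\phi(\alpha;w,w',z)\varphi(w)\,d\mu(w)$.

  For $Y>0$, the kernel $\exp(-\pi Y\|\sigma_w^{-1}\sigma_{w''}\|^2)$
  is a point-pair invariant. The associated integral operator
  multiplies $\varphi$ by the same scalar as it does the eigenfunction
  $v^{1/2+\nu}$ (see \cite[\S1.8]{Iw}), namely
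  \[
    \int_\HH e^{-\pi Y(1+u^2+v^2)/v}\,v^{1/2+\nu}\,d\mu(w)
    =\frac{1}{Y^{1/2}}\int_0^\infty e^{-\pi Y(v+1/v)}v^\nu\,\frac{dv}{v}
    =\frac{2K_\nu(2\pi Y)}{Y^{1/2}} .
  \]
  For $n=ad>0$, take $Y=ny$ and $w''=\alpha w'$. The sum of
  $\varphi(\alpha w')$ over the representatives of determinant $n$ is
  $n^{1/2}\lambda_\varphi(n)\varphi(w')$, because a newform is an
  eigenfunction of all the Hecke operators. So these representatives
  contribute
  \[
    4y^{1/2}\lambda_\varphi(n)K_\nu(2\pi|n|y)\,e(nx)\,\varphi(w').
  \]
  The same formula holds for $n<0$. Indeed, negating the second column
  of $\alpha$ and replacing $w'$ by $-\overline{w'}$ leaves
  $\|\sigma_w^{-1}\alpha\sigma_{w'}\|$ unchanged, while
  $\lambda_\varphi(|n|)\varphi(-\overline{w'})
  =\lambda_\varphi(n)\varphi(w')$. Now sum over $n$ and compare with
  \eqref{eq:phi}.
\end{proof}

By \eqref{eq:symmetry} and the lemma,
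$\int_{X_p}\vartheta(w,w,z)\varphi(z)\,d\mu(z)=2\varphi(w)^2$.
Multiplication by $\lambda_\varphi(-1)$ turns this into
\[
  \int_{X_p}\vartheta(w,w,z)\,\overline{\varphi(z)}\,d\mu(z)
  =2|\varphi(w)|^2 .
\]
Integrating against $\Psi(w)$ over $X_p$ gives \eqref{eq:period}.

\section{The basic inequality}\label{sec:basic}

It remains to prove \eqref{eq:basic}. Until \S\ref{sec:end}, we fix
$\rho>0$ and write $b(D):=b(D,\rho)$. Every nonzero discriminant is
uniquely of the form $dk^2$ with $k\geq1$ and $d$ a fundamental
discriminant, where we count $1$ as fundamental.

\subsection{Shimura's relation}
The following relation is classical. We include a proof that applies
directly to \eqref{eq:b}.

\begin{lemma}\label{lem:hecke}
  For fundamental $d$, we have the identity of formal Dirichlet series
  \[
    \sum_{k\geq1}\frac{b(dk^2)}{k^s}
    =b(d)\prod_{\ell\text{ prime}}
    \Bigl(1-\frac{\chi_d(\ell)}{\ell^{s+1/2}}\Bigr)
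    \sum_{n\geq1}\frac{\lambda(n)}{n^s}.
  \]
\end{lemma}

\begin{proof}
  Let $D\neq0$ be a discriminant, $\ell$ a prime, and $G_D(w)$ the sum
  over $\cQ_D$ in \eqref{eq:b}. The Hecke operator is given by
  $\ell^{1/2}T_\ell G_D(w)=\sum_gG_D(gw)$, where $g$ runs over integral
  matrices of determinant $\ell$ modulo $\Gamma$ on the left.
  Substituting $Q'=Q\circ g$, we obtain the sum $G_{D\ell^2}(w)$ with
  each $Q'$ weighted by the number of lattices $g^{-1}\Z^2$ on which it
  is integer valued. These lattices are $\Z^2+\Z\mathbf v/\ell$, with
  $\mathbf v$ running over primitive vectors representing
  $\mathbb P^1(\mathbb F_\ell)$. If $Q'=[A,B,C]$ in a basis of $\Z^2$
  beginning with $\mathbf v$, then the condition is that
  $\ell^2\mid A$ and $\ell\mid B$. There are two cases.
  \begin{itemize}
  \item If $\ell\mid Q'$, the condition says that $\mathbf v$ is a zero
    modulo $\ell$ of $Q'/\ell\in\cQ_D$. By \eqref{eq:zeros}, the weight
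    is $1+\chi_D(\ell)+\ell\,1_{\ell^2\mid Q'}$.
  \item If $\ell\nmid Q'$, then by \eqref{eq:zeros} exactly one
    $\mathbf v$ has $\ell\mid A$. For it, $B^2-4AC=D\ell^2$ forces
    $\ell\mid B$, hence $\ell\nmid C$, hence $\ell^2\mid A$. (For
    $\ell=2$, the even number $AC=(B/2)^2-D$ is a difference of two
    integers $\equiv0,1\pmod4$, so is divisible by $4$.) The weight
    is $1$.
  \end{itemize}
  Thus $\ell^{1/2}T_\ell G_D=G_{D\ell^2}+\chi_D(\ell)G_D+\ell
  G_{D/\ell^2}$. As $T_\ell$ is self-adjoint,
  \[
    \lambda(\ell)\,b(D)
    =b(D\ell^2)+\chi_D(\ell)\ell^{-1/2}\,b(D)+b(D/\ell^2).
  \]
  For $\ell\nmid k$, the numbers $b_j:=b(dk^2\ell^{2j})$ therefore
  satisfy $b_1=(\lambda(\ell)-\chi_d(\ell)\ell^{-1/2})b_0$ and
  $b_{j+1}=\lambda(\ell)b_j-b_{j-1}$ for $j\geq1$. Equivalently,
  \[
    \sum_{j\geq0}\frac{b_j}{\ell^{js}}
    =b_0\,\frac{1-\chi_d(\ell)\ell^{-s-1/2}}
    {1-\lambda(\ell)\ell^{-s}+\ell^{-2s}} .
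  \]
  Applying this one prime at a time proves the lemma.
\end{proof}

\subsection{Amplification by squares}

\begin{lemma}\label{lem:amplify}
  Uniformly in $\rho>0$, fundamental $d$ and $K\geq1$,
  \[
    \sum_{k\leq K}\frac Kk\,|b(dk^2)|^2
    \ll K^{\eps}\sum_{k\leq K}|b(dk^2)|^2 .
  \]
\end{lemma}

\begin{proof}
  Comparing coefficients in Lemma \ref{lem:hecke}, before and after
  dividing by the product over $\ell$, gives
  \[
    |b(dk^2)|\leq|b(d)|\sum_{mn=k}\frac{|\lambda(n)|}{m^{1/2}},
    \qquad
    |\lambda(k)\,b(d)|\leq\sum_{mn=k}\frac{|b(dn^2)|}{m^{1/2}} .
  \]
  Square these, and apply the Cauchy--Schwarz inequality, the divisor
  bound and (B). The first inequality yields
  \[
    \sum_{k\leq K}\frac{|b(dk^2)|^2}{k}
    \ll K^\eps|b(d)|^2\sum_{m,n\leq K}\frac{\lambda(n)^2}{m^2n}
    \ll K^{2\eps}|b(d)|^2,
  \]
  and the second yields
  \[
    K|b(d)|^2\ll\sum_{k\leq K}|\lambda(k)\,b(d)|^2
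    \ll K^\eps\sum_{m,n\leq K}\frac{|b(dn^2)|^2}{m}
    \ll K^{2\eps}\sum_{n\leq K}|b(dn^2)|^2 .
  \]
  Combine the two estimates and rename $\eps$.
\end{proof}

\subsection{Removing the weight}\label{sec:end}
In each component of \eqref{eq:hsharp}, the frequencies differ by
multiples of $1/p$. Parseval's identity on $0\leq x\leq p$ and the
substitution $\rho=|D|y/p^2$ give
\begin{equation}\label{eq:J}
  J(\kappa)=\int_0^\infty
  \sum_{\substack{0<|D|\leq\rho p^2/y_0\\ p\mid D}}
  \Bigl(\frac{\rho p^2}{|D|}\Bigr)^{\kappa}|b(D,\rho)|^2\,
  \frac{d\rho}{\rho^2}.
\end{equation}
Take $\kappa=1/2$ and $0<\eps<1$. For $\rho\geq1$, the bound
\eqref{eq:trivial} implies $|b(D,\rho)|^2\ll|D|^{5/2}e^{-\rho}$. So the
range $\rho>p^\eps$ contributes
\[
  \ll\int_{p^\eps}^\infty(\rho p^2)^4e^{-\rho}\,d\rho\ll1 .
\]
For $\rho\leq p^\eps$, write $D=dk^2$ with $d$ fundamental, and
consider the terms with a given $d$.
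\begin{itemize}
\item If $p\nmid d$, then $p\mid k$. The weight
  $(\rho p^2/|D|)^{1/2}$ is then at most $\rho^{1/2}\leq p^\eps$.
\item If $p\mid d$, then $k$ runs over all positive integers up to
  $K:=(\rho p^2/(y_0|d|))^{1/2}\ll p$, and the weight is at most $K/k$.
  By Lemma \ref{lem:amplify}, we may remove it at the cost of a factor
  $O(p^\eps)$.
\end{itemize}
Without the weight, the sum in \eqref{eq:J} is the one for $\kappa=0$.
Hence $J(\tfrac12)\ll1+p^\eps J(0)$. This is \eqref{eq:basic}, and the
proof of Theorem \ref{thm:main} is complete. \qed

\end{document}
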